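\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\J}{\mathcal J}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ee}{\mathfrak e}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\dt}{\partial_t}
\newcommand{\dd}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf 1}
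\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\uu}{\vec u}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[Thermalization of the 2-$d$ Zakharov-Yukawa system]
{Thermalization of the two-dimensional Zakharov-Yukawa system by finitely many modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the approach to equilibrium for the Zakharov-Yukawa system on $\T^2$, a Schr\"odinger-wave system with coupling $\jb{\nabla}^{2\g}$, whose Gibbs measure was constructed by Seong for $0\le\g<1$. We put five real Fourier modes of the wave component in contact with a heat bath of arbitrarily small strength. All other modes, including the entire Schr\"odinger component, are neither damped nor forced. For $0\le\g<\frac12$, we prove that the Gibbs measure is then mixing on the level sets of the mass. This holds for every limit of the frequency-truncated dynamics and, in time average, uniformly in the truncation. If the bath acts on all wave modes, the same is true for $0\le\g<1$. The main step is a rigidity theorem for the Liouville equation of the Hamiltonian system: a bounded solution which does not depend on the five velocities is a function of the mass. Its proof is a Lie bracket argument for merely measurable functions, along vector fields whose divergence has infinite variance.
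\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Approach to equilibrium for the Zakharov-Yukawa system}

This paper concerns the long time statistics of the following system on $\T^2=(\R/2\pi\Z)^2$:
\begin{equation}\label{ZY}
\begin{cases}
i\dt u+\Delta u=uw,\\
\dt^2w+(1-\Delta)w=-\jb{\nabla}^{2\g}|u|^2 .
\end{cases}
\end{equation}
It interpolates between the Yukawa system ($\g=0$) and the Zakharov system ($\g=1$). The study of its Gibbs measure goes back to Lebowitz, Rose, and Speer \cite{LRS} and Bourgain \cite{Bo94} in one dimension. On $\T^2$, Seong \cite{Se} constructed the Gibbs measure for $0\le\g<1$ and proved its invariance for $0\le\g<\frac13$. For $\g=1$ the measure cannot be normalized \cite{OST}. See \cite{Se3} for the measure on $\T^3$.

Invariance says that the Gibbs measure is \emph{an} equilibrium. The reason for studying it is the expectation that it is \emph{the} equilibrium, so that time averages along a solution agree with Gibbs averages. We know of no isolated nonlinear Hamiltonian PDE on a compact domain for which this ergodic hypothesis has been proved, and we do not prove it for \eqref{ZY}. Our goal is to show that it becomes true after a perturbation which is finite-dimensional and arbitrarily small.

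Fix friction coefficients $\nu_k=\nu_{-k}\ge0$, $k\in\Z^2$, and let $\nu$ be the corresponding Fourier multiplier. We consider
\begin{equation}\label{ZYb}
\begin{cases}
i\dt u+\Delta u=uw,\\
\dt^2w+\nu\dt w+(1-\Delta)w=-\jb{\nabla}^{2\g}\wick{|u|^2}+\sqrt{2\nu}\,\jb{\nabla}^{\g}\xi ,
\end{cases}
\end{equation}
where $\xi$ is a real space-time white noise and $\wick{|u|^2}$ is the Wick square. The heat bath acts only on the wave modes in $\K=\{k:\nu_k>0\}$. We assume one of the following.
\begin{itemize}
\item[(A)] (finite-dimensional bath). $0\le\g<\frac12$ and $\K\supset\{0,\pm k_1,\pm k_2\}$, where $k_1,k_2$ is a basis of $\Z^2$ with $k_1\cdot k_2\neq0$.
\item[(B)] (bath on all wave modes). $0\le\g<1$ and $\K=\Z^2$.
\end{itemize}
The main example is $\K=\{0,\pm(1,0),\pm(1,1)\}$, which amounts to five real degrees of freedom.

Earlier results on the ergodicity of Gibbs measures for dispersive equations use damping and noise in every mode. See \cite{LMW,CFL} for the Schr\"odinger equation and \cite{To20,To23} for wave equations. Finite-dimensional noise was treated by Hairer and Mattingly \cite{HM} for the Navier-Stokes equations and by Debussche and Odasso \cite{DO} for the damped Schr\"odinger equation. There the high frequencies are dissipated, and the resulting contraction is essential to the proofs. Baths acting on a small part of a Hamiltonian system are understood for finite chains of oscillators \cite{EPR}; see also \cite{JP}. In case (A), infinitely many modes are undamped and the solutions are distributions, so neither a contraction nor H\"ormander's theorem is available. We are not aware of an earlier ergodicity result for a nonlinear Hamiltonian PDE on a compact domain in which both the damping and the noise are finite-dimensional.

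\subsection{The Gibbs measure and the truncated dynamics}

We give $\T^2$ unit measure and write $e_n=e^{in\cdot x}$, $v=\dt w$, and $\uu=(u,w,v)$. Let $\mu$ be the law of
\[
u=\sum_n\frac{g_n}{\jb n}e_n,\qquad w=\sum_k\frac{h_k}{\jb k^{1-\g}}e_k,\qquad v=\sum_k\jb k^{\g}h_k'e_k,
\]
where $g_n,h_k,h'_k$ are standard complex Gaussians, independent except that $w$ and $v$ are real. With $\pi_N$ the projection onto $\{|n|\le N\}$, set
\[
\wick{|\pi_Nu|^2}=|\pi_Nu|^2-\sum_{|n|\le N}\jb n^{-2},\qquad M_N=\int\wick{|\pi_Nu|^2}\,dx,\qquad V_N=\int w\wick{|\pi_Nu|^2}\,dx.
\]
Fix $K>0$. For $0\le\g<1$ and every $p<\infty$, the variables $M_N$ and $V_N$ converge in $L^p(\mu)$ to limits $M$ (the mass) and $V$. By \cite[Theorem 1.5]{Se}, we also have\footnote{The result is stated there for $\frac12V_N$, which is equivalent since $p$ is arbitrary.}
\begin{equation}\label{Seong}
\ind_{\{|M_N|\le K\}}e^{-V_N}\longrightarrow\ind_{\{|M|\le K\}}e^{-V}\quad\text{in }L^p(\mu).
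\end{equation}
Normalizing these densities gives the truncated Gibbs measure $\rho_N$ and the Gibbs measure $\rho$.

Consider the truncated system
\begin{equation}\label{ZYN}
\begin{cases}
i\dt u+\Delta u=\pi_N(w\,\pi_Nu),\\
\dt^2w+\nu\dt w+(1-\Delta)w=-\jb{\nabla}^{2\g}\wick{|\pi_Nu|^2}+\sqrt{2\nu}\,\jb{\nabla}^{\g}\xi .
\end{cases}
\end{equation}
It consists of a finite-dimensional Langevin system and decoupled linear equations for the remaining modes. It conserves $M_N$, has global solutions, and preserves $\rho_N$. Let $\uu^N$ be its stationary solution with law $\rho_N$. By a \emph{Gibbs solution} of \eqref{ZYb} we mean any limit in law of a subsequence of $\uu^N$, for the topology of locally uniform convergence of each Fourier coefficient. Gibbs solutions exist, solve \eqref{ZYb}, conserve $M$, and are stationary with law $\rho$ (Lemma \ref{LEM:sol}).

\subsection{Mixing of the Gibbs measure}

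Since the mass is conserved, the best one can hope for is mixing on its level sets. Let $\Pi f=\E_\rho[f\,|\,M]$, and let $\EE$ denote expectation over the dynamics. Here is our main result.

\begin{theorem}[Mixing of the Gibbs measure]\label{THM:1}
Assume \textup{(A)} or \textup{(B)}, and let $f,g$ be bounded real Borel functions.

\noindent\textup{(i)} Every Gibbs solution $\uu$ satisfies
\[
\lim_{t\to\infty}\EE\big[f(\uu(0))\,g(\uu(t))\big]=\int\Pi f\,\Pi g\,d\rho
\]
and, almost surely,
\[
\lim_{T\to\infty}\frac1T\int_0^Tg(\uu(t))\,dt=(\Pi g)(\uu(0)).
\]

\noindent\textup{(ii)} As $N,T\to\infty$, with no relation between $N$ and $T$,
\[
\frac1T\int_0^T\bigg|\EE\big[f(\uu^N(0))\,g(\uu^N(t))\big]-\int\Pi f\,\Pi g\,d\rho\bigg|\,dt\longrightarrow0 .
\]
\end{theorem}

Part (i) says that an initial distribution $f\,d\rho$ relaxes to the mixture of Gibbs states with the same distribution of the mass. Part (ii) says that the time needed to thermalize a given observable stays bounded as the number of degrees of freedom tends to infinity, although the bath touches only five of them.

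\begin{remark}\rm
The assumption $0\in\K$ is necessary. If $\nu_0=0$, then the mean of $w$ plus $M$ is an undamped harmonic oscillator.
\end{remark}

\begin{remark}\rm
We neither prove nor use uniqueness for \eqref{ZYb}. Theorem \ref{THM:1} applies to every Gibbs solution, hence to the limiting dynamics whenever \eqref{ZYN} converges. The proof gives no rate of convergence. The case of finite $\K$ and $\frac12\le\g<1$ remains open.
\end{remark}

\subsection{Rigidity for the Liouville equation}

We deduce Theorem \ref{THM:1} from a statement about the Hamiltonian system, that is, \eqref{ZYb} with $\nu=0$. Let $\LL$ be its vector field, written out in \eqref{L} below. A \emph{test polynomial} is a finite sum of terms $\chi(t)P$, where $\chi\in C_c^\infty(\R)$ and $P$ is a polynomial in finitely many Fourier coefficients and their conjugates.

\begin{theorem}[Rigidity]\label{THM:2}
Let $\g$ and $\K$ satisfy \textup{(A)} or \textup{(B)}. Suppose that $F\in L^\infty(dt\otimes\rho)$ solves the Liouville equation
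\begin{equation}\label{Liou}
\int_\R\int F_t\,(\dt+\LL)P\,d\rho\,dt=0\quad\text{for all test polynomials }P,
\end{equation}
and that $F$ does not depend on the Fourier coefficients $v_k$, $k\in\K$. Then $F$ is a function of $M$ alone.
\end{theorem}

In particular, for $\g<\frac12$ and any $\rho$-preserving flow of the Hamiltonian system, every bounded measurable first integral which does not involve the five velocities is a function of the mass.

The passage from Theorem \ref{THM:2} to Theorem \ref{THM:1} is a dissipation argument in the spirit of Fritz, Funaki, and Lebowitz \cite{FFL}. The proof of Theorem \ref{THM:2} has three steps.

First, two commutators with $\LL$ show that, for $k\in\K$, the function $F$ is invariant under the gauge vector field $X_k\colon u\mapsto-ie_ku$. We express invariance by integration by parts, as in the classical KMS condition \cite{AmS}.

Second, we reach all $k\in\Z^2$. Formally, $[X_l,[\LL,X_{l'}]]=2(l\cdot l')X_{l+l'}$. This identity underlies the controllability results of Duca and Nersesyan \cite{DN}, and the generation of new modes from old ones goes back to \cite{AS,HM}. It cannot be used here as it stands. The function $F$ is only measurable, the divergence of $X_l$ with respect to $\rho$ has infinite variance, and that of $[\LL,X_l]$ is more singular still. We use instead the commutator of two gauge fields at times a distance $\tau$ apart. We replace the flow by its first order expansion, and we show that all errors are $o(\tau)$.

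Third, gauge invariance allows us to cancel the potential in the Schr\"odinger equation. The remaining system is explicitly solvable. We split its vector fields by time frequency, as is done in quantum control \cite{BCS}, and show that they generate all finite-dimensional rotations of $u$ and all shifts of the wave modes.

\subsection{Organization of the paper}
Section \ref{SEC:2} contains notations and preliminary lemmas. In Section \ref{SEC:3}, we derive Theorem \ref{THM:1} from Theorem \ref{THM:2}. We establish gauge invariance in Section \ref{SEC:4}, remove the interaction in Section \ref{SEC:5}, and finish the proof of Theorem \ref{THM:2} in Section \ref{SEC:6}.

\section{Notations and preliminary lemmas}\label{SEC:2}

\subsection{Notations}
We write $u_n,w_k,v_k$ for Fourier coefficients and use Wirtinger derivatives, with $w_{-k}=\overline{w_k}$ and $v_{-k}=\overline{v_k}$. Under $\mu$, the variables
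\[
z_k=2^{-1/2}\big(\jb k^{1-\g}w_k+i\jb k^{-\g}v_k\big),\qquad k\in\Z^2,
\]
are independent standard complex Gaussians. The symbols $\E$ and $\|\cdot\|$ denote the expectation and the $L^2$-norm with respect to $\mu$. An exponent $a\pm$ stands for $a\pm\eps$ with $\eps>0$ arbitrarily small. We set
\[
\Om(n,k)=|n+k|^2-|n|^2=k\cdot(2n+k).
\]

\subsection{Tools from stochastic analysis}
A \emph{polynomial} is an element of a finite sum of Wiener chaoses of $\mu$. It is \emph{cylindrical} if it involves finitely many modes. We use the following standard facts \cite{Bog}. On polynomials of bounded degree all $L^p(\mu)$-norms, $p<\infty$, are equivalent, so $\|PP'\|\les\|P\|\|P'\|$. Cylindrical polynomials are dense in each chaos, in $L^p(\mu)$, and in the Gaussian Sobolev spaces. An $L^2$-function which is orthogonal to the ranges of the adjoints of the derivatives in some Gaussian variables does not depend on these variables.

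\subsection{Quadratic forms}
For $p\in\Z^2$ and $b\in\ell^\infty(\Z^2)$, let $\Op_p[b]$ be the operator $e_n\mapsto b_ne_{n+p}$, and let
\[
Q_p[b]=\sum_nb_n\big(\bar u_{n+p}u_n-\ind_{\{p=0\}}\jb n^{-2}\big).
\]
Then
\begin{equation}\label{Qnorm}
\|Q_p[b]\|^2=\sum_n\frac{|b_n|^2}{\jb n^2\jb{n+p}^2}\les\jb p^{-2+}\|b\|_{\ell^\infty}^2 .
\end{equation}
Set $r_p=Q_p[1]$, so that $M=r_0$ and $V=\sum_kw_kr_k$. For $B=\Op_p[b]$, define the derivation $X_B$, acting only on $u$, by
\[
X_Bu_{n+p}=-ib_nu_n,\qquad X_B\bar u_n=ib_n\bar u_{n+p},
\]
and extend linearly in $B$. We have $[X_B,X_{B'}]=X_{i[B,B']}$. Write $X_k=X_{\Op_k[1]}$. The Hamiltonian vector field is
\begin{equation}\label{L}
\LL=\LL_0+\LL_1,\qquad\LL_1=\sum_kw_kX_k-\sum_k\jb k^{2\g}r_{-k}\,\dd_{v_k},
\end{equation}
where $\LL_0$ generates the linear flow $u_n\mapsto e^{-it|n|^2}u_n$, $z_k\mapsto e^{-it\jb k}z_k$. Composition with this flow is an isometry of $L^2(\mu)$, denoted by $e^{t\LL_0}$.

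For finitely supported $b$, a direct computation gives
\begin{equation}\label{XQ}
X_kQ_p[b]=iQ_{p+k}[b_n-b_{n+k}]+i\ind_{\{k=-p\}}\sum_nb_n\big(\jb n^{-2}-\jb{n+p}^{-2}\big).
\end{equation}
The last sum converges absolutely for bounded $b$, and we take \eqref{XQ} as the definition in that case. The series $\LL_1Q_p[b]=\sum_kw_kX_kQ_p[b]$ is orthogonal, and it converges by \eqref{Qnorm} since $\g<1$. Both $X_kQ_p[b]$ and $\LL_1Q_p[b]$ are the $L^2$-limits of their values for truncated symbols, uniformly for $\|b\|_{\ell^\infty}\le1$. In particular, $X_kr_p=0$ and $[X_k,\LL_1]=0$.

For $\zeta\in\R^2$, let $W(p,\zeta)$ and $q(p,\zeta)$ be the operator $\Op_p[b]$ and the form $Q_p[b]$ with $b_n=e^{i\zeta\cdot(2n+p)}$. Then
\begin{equation}\label{q}
\begin{split}
e^{t\LL_0}q(p,\zeta)&=q(p,\zeta+tp),\\
X_kq(p,\zeta)&=2\sin(\zeta\cdot k)\,q(p+k,\zeta)+\ind_{\{k=-p\}}\kappa(p,\zeta),
\end{split}
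\end{equation}
where the constant $\kappa(p,\zeta)$ is $O(\jb p^{0+})$ and vanishes at $\zeta=0$. For fixed $p$ and $|\zeta|\les1$, it follows from \eqref{Qnorm} and \eqref{XQ} that
\begin{equation}\label{qsmall}
|\kappa(p,\zeta)|+\|q(p,\zeta)-r_p\|\les|\zeta|^{1-},\qquad\|\LL_1q(p,\zeta)\|\les|\zeta|^{1-\g-}.
\end{equation}
Finally, set $X_l(s)=e^{s\LL_0}X_le^{-s\LL_0}=X_{W(l,sl)}$. We have $[\LL_0,X_l(s)]=\dd_sX_l(s)$ and
\begin{equation}\label{Weyl}
[X_l(s),X_{l'}(s')]=2\sin\big((s'-s)\,l\cdot l'\big)\,X_{W(l+l',\,sl+s'l')}.
\end{equation}

\subsection{Vector fields with a square-integrable divergence}
Let $\mathcal B$ be the algebra of finite sums of operators $\Op_p[b]$ such that $b$ and $\Om(\cdot,p)b$ are bounded. For $B=\Op_p[b]$ set $\dot Q_B=Q_p[i\Om(\cdot,p)b]$, and extend linearly. Let $\vartheta=(\vartheta_k,\vartheta'_k)_k$ be polynomials in $u$ of degree at most two, with $\sum_k(\|\vartheta_k\|^2+\|\vartheta'_k\|^2)<\infty$. For $B\in\mathcal B$, we identify the pair $(B,\vartheta)$ with
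\[
\V=X_B+\sum_k(\vartheta_k\dd_{z_k}+\vartheta'_k\dd_{\bar z_k}),
\]
and we set
\begin{equation}\label{adj}
\V^*P=-\V P-\Big(\dot Q_B-\sum_k(\vartheta_k\bar z_k+\vartheta'_kz_k)\Big)P .
\end{equation}
We say that $\V$ \emph{annihilates} $F\in L^2(\mu)$ if $\E[F\,\V^*P]=0$ for all cylindrical polynomials $P$.

\begin{lemma}\label{LEM:Lie}
The fields $(B,\vartheta)$ which annihilate a given $F\in L^2(\mu)$ form a Lie algebra, with
\[
\big[(B,\vartheta),(\tilde B,\tilde\vartheta)\big]=\big(i[B,\tilde B],\,X_B\tilde\vartheta-X_{\tilde B}\vartheta\big).
\]
\end{lemma}

\begin{proof}
Let $B=\Op_p[b]$. In the variables $g_n=\jb nu_n$, the derivation $X_B$ acts on the chaos expansion as the second quantization of a bounded operator, plus a contraction against the kernel $-ib_n\Om(n,p)\jb n^{-1}\jb{n+p}^{-1}\in\ell^2$. Hence it is bounded on polynomials of bounded degree. The same holds for the rest of $\V$, and for $\V^*$, by the Cauchy-Schwarz inequality in $k$ and the equivalence of norms. Gaussian integration by parts shows that $\V^*$ is the transpose of $\V$. Thus $\E[F\,\V^*P]=0$ extends to all polynomials $P$, and $[\V,\tilde\V]^*=[\tilde\V^*,\V^*]$. The derivation $[\V,\tilde\V]$ is identified by its action on the coordinates.
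\end{proof}

\subsection{Counting estimates for lattice points}

\begin{lemma}\label{LEM:count}
The following estimates hold.

\noindent\textup{(i)} For $\ld\ge R\ge1$ and uniformly in $n$,
\[
\sum_{|k|\le R}\min\Big(1,\frac{\ld}{|\Om(n,k)|}\Big)\les\ld R^{0+}.
\]
\textup{(ii)} For $\ld\ge\jb k$,
\[
\sum_n\frac1{\jb n^2\jb{n+k}^2}\min\Big(1,\frac{\ld}{|\Om(n,k)|}\Big)^2\les\ld\jb k^{-4+}.
\]
\textup{(iii)} For $0\le\g<\frac12$,
\[
\sum_{k,n}\frac{\jb k^{2\g}(\jb n+\jb k)^{2\g+}}{\jb n^2\jb{n+k}^2\jb{\Om(n,k)+\jb k}^2}<\infty .
\]
\end{lemma}

\begin{proof}
(i) The set $\{x:|x|\le R,\ |\Om(n,x)|\le\ld'\}$ is the intersection of a disc with an annulus or a disc. It has area $O(\ld')$ and perimeter $O(R)$, so it contains $O(\ld'+R)$ lattice points. Sum over dyadic $\ld'\in[\ld,\ld R^2]$. The remaining $k$ contribute $O(1)$.

In (ii) and (iii) we may assume $|k|\gg1$. The region $|\Om(n,k)|\ge\frac12|k|^2$ contributes $O(\ld|k|^{-4+})$ to (ii) and, for each $k$, $O(|k|^{4\g-6+})$ to (iii). Outside it, $\jb n\sim\jb{n+k}\sim|k|+|n_\perp|$, where $n_\perp$ is the component of $n$ orthogonal to $k$.

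For (ii), the strip $|\Om(n,k)|\le\ld'$ has width $\ld'/|k|\gtrsim1$, so the sum of $(|k|+|n_\perp|)^{-4}$ over it is $O(\ld'|k|^{-4})$. Sum over dyadic $\ld'\ge\ld$.

For (iii), let $d$ be the greatest common divisor of the coordinates of $k$. The lattice points of a line $n\cdot k=j$ are $|k|/d$ apart, so the sum of $(|k|+|n_\perp|)^{2\g-4+}$ over the line is $O(d|k|^{2\g-4+})$. The sum over $j$ costs a constant. Finally, $\sum_kd|k|^{4\g-4+}\le\sum_dd^{4\g-3+}\sum_{k'\ne0}|k'|^{4\g-4+}<\infty$.
\end{proof}

\section{Reduction to the Liouville equation}\label{SEC:3}

This section proves Theorem \ref{THM:1}, taking Theorem \ref{THM:2} for granted. Let $\LL^N$ be the Hamiltonian part of \eqref{ZYN}. For a cylindrical polynomial $P$, we have $\LL^NP\to\LL P$ in every $L^p(\mu)$, $p<\infty$. The generator of \eqref{ZYN} is $\LL^N+\mathcal S$, where
\[
\mathcal S=\sum_k\nu_k\jb k^{2\g}A_{-k}\dd_{v_k},\qquad A_k=\dd_{v_k}-\jb k^{-2\g}v_{-k}.
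\]

\subsection{Gibbs solutions}
We begin with the usual compactness argument \cite{AC,BTT}.

\begin{lemma}\label{LEM:sol}
The laws of $\uu^N$ are tight. Every limit $\uu$ is stationary with law $\rho$, conserves $M$, and solves \eqref{ZYb}, with the Fourier coefficients of the nonlinear terms understood as $L^2(\rho)$-limits of their truncations. Along the subsequence, $\EE[f(\uu^N(0))g(\uu^N(t))]\to\EE[f(\uu(0))g(\uu(t))]$ for bounded Borel $f,g$.
\end{lemma}

\begin{proof}
By stationarity and \eqref{Seong}, the drift of each Fourier coefficient has moments bounded uniformly in $N$ and $t$. Kolmogorov's criterion gives tightness. For a coordinate $x$, the differences $\LL^Nx-\LL^Lx$ and $M_N-M_L$ tend to zero in $L^2(\rho_N)$ as $L\to\infty$, uniformly in $N\ge L$. We can therefore pass to the limit in the integrated equations and in the conservation of $M_N$. Since $\rho_N\to\rho$ in total variation, the last claim extends from continuous to Borel functions.
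\end{proof}

\subsection{The proof of Theorem \ref{THM:1}}
By approximation in $L^1(\rho)$, we may assume that $f$ is a smooth compactly supported function of finitely many modes. Define $F^N_t$ by
\[
\EE\big[f(\uu^N(0))g(\uu^N(t))\big]=\int F_t^Ng\,d\rho_N\quad\text{for all }g.
\]
For large $N$, this function involves only the finite-dimensional part of \eqref{ZYN}. It satisfies $|F_t^N|\le\|f\|_{L^\infty}$ and $\dt F^N=(-\LL^N+\mathcal S)F^N$. Since $\LL^N$ is antisymmetric in $L^2(\rho_N)$, the standard energy identity gives
\begin{equation}\label{diss}
\int_0^\infty d^N(t)\,dt\le\frac12\|f\|_{L^\infty}^2,\qquad d^N(t):=\sum_k\nu_k\jb k^{2\g}\int|\dd_{v_k}F^N_t|^2d\rho_N .
\end{equation}

\begin{lemma}\label{LEM:lim}
Suppose that $N_j,t_j\to\infty$ and $\int_{t_j-R}^{t_j+R}d^{N_j}dt\to0$ for every $R$. Then $\int F^{N_j}_{t_j}g\,d\rho_{N_j}\to\int\Pi f\,\Pi g\,d\rho$.
\end{lemma}

\begin{proof}
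By \eqref{Seong}, the densities of $F^{N_j}_{t_j+t}\rho_{N_j}$ with respect to $\mu$ are bounded in $L^2(\mu)$. Their integrals against a cylindrical polynomial are uniformly Lipschitz in $t$. Along a subsequence they converge weakly, for every $t\in\R$, to the density of $F_t\rho$, where $F$ is bounded and weakly continuous in $t$.

For $k\in\K$ and a cylindrical polynomial $P$, we have $|\int F^N_tA_kP\,d\rho_N|^2\les_{k,P}d^N(t)$. Hence $\int F_tA_kP\,d\rho=0$, which means that $F$ does not depend on $v_k$. It also follows that the term $\mathcal SP$ drops out of the limiting equation, so \eqref{Liou} holds. By Theorem \ref{THM:2}, $F_t$ is a function of $M$.

For bounded continuous $\psi$, the conservation of $M_N$ gives $\int F_t^N\psi(M_N)\,d\rho_N=\int f\psi(M_N)\,d\rho_N$. In the limit, this identifies $F_0=\Pi f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
(i) Take a subsequence along which $\uu^N\to\uu$ in law and $d^N(t)\,dt$ converges vaguely to a measure $\mathfrak d$. This measure is finite by \eqref{diss}. Given $t_j\to\infty$, choose $N_j\ge j$ in the subsequence so that $\int_{t_j/2}^{2t_j}d^{N_j}dt\le\mathfrak d([t_j/2,\infty))+j^{-1}$, and so that the correlations of $\uu^{N_j}$ and $\uu$ at time $t_j$ differ by at most $j^{-1}$. Lemma \ref{LEM:lim} gives the first claim. Applied with both functions equal to $g-\Pi g$, it shows that the time averages of $g-\Pi g$ tend to zero in mean square. They converge almost surely by Birkhoff's theorem, and $\Pi g$ is conserved. This proves the second claim.

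(ii) If the claim fails, there are $\delta>0$ and $N_j,T_j\to\infty$ such that the integrand exceeds $\delta$ on a subset of $[0,T_j]$ of measure at least $\delta T_j$. By \eqref{diss} and Fubini's theorem, this subset contains $t_j\ge\delta T_j/2$ with $\int_{|t-t_j|\le\sqrt{T_j}}d^{N_j}dt\les T_j^{-1/2}$. This contradicts Lemma \ref{LEM:lim}.
\end{proof}

\section{Gauge invariance}\label{SEC:4}

From now on, $F$ is as in Theorem \ref{THM:2}, extended by zero to $\{|M|>K\}$. Set
\[
\I(P)=\int_\R\E\big[F_te^{-V}P_t\big]dt,\qquad D=\dt+\LL,\qquad Y_kP=X_kP-r_kDP .
\]
By \eqref{Seong}, $|\I(P)|\les\int\|P_t\|dt$. All test functions below have compact support in $t$, and their norms are understood to be uniform in $t$. The Liouville equation reads $\I(DP)=0$.

We call $k\in\Z^2$ \emph{good} if $\I(Y_kP)=0$ for all test polynomials $P$. Formally, this means $\I(X_kP+P\LL r_k)=0$, which is the weak form of $X_kF=0$. The latter expression has no direct meaning, because $\sum_n\Om(n,k)^2\jb n^{-4}=\infty$ for $k\neq0$. Our goal in this section is the following result.

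\begin{proposition}\label{PROP:good}
Every $k\in\Z^2$ is good.
\end{proposition}

\subsection{The modes in contact with the bath}

\begin{lemma}\label{LEM:bath}
If $k\in\K$, then $k$ is good and $F$ does not depend on $w_k$.
\end{lemma}

\begin{proof}
By assumption, $\I(A_kP)=0$. By continuity, this also holds for non-cylindrical polynomials such as $DP$. From \eqref{L},
\[
A'_k:=[A_k,D]=\dd_{w_k}-\jb k^{2-2\g}w_{-k}-r_k .
\]
Hence $\I(A_k'P)=0$, and this again extends to all polynomials. Under $\rho$ and given the other variables, $w_k$ is Gaussian, and $-A'_{\pm k}$ are the transposes of $\dd_{w_{\pm k}}$. So $F$ does not depend on $w_k$. Since $[\dd_{w_k},D]=X_k-\jb k^2\dd_{v_k}$, we have
\[
Y_kP=A_k'DP-D\big(\dd_{w_k}P-\jb k^{2-2\g}w_{-k}P\big)+\jb k^2A_kP ,
\]
and $\I$ vanishes on each term on the right.
\end{proof}

This proves Proposition \ref{PROP:good} in case (B). In case (A) we need the next lemma.

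\begin{lemma}[Saturation]\label{LEM:sat}
Let $\g<\frac12$. If $l$ and $l'$ are good, $l\cdot l'\ne0$, and $l+l'\neq0$, then $l+l'$ is good.
\end{lemma}

Indeed, Lemma \ref{LEM:sat} first shows that all nonzero multiples of $k_1$ and $k_2$ are good. Then $m_1k_1+m_2k_2$ is good for $m_1m_2\ne0$, since $m_1k_1\cdot m_2k_2\ne0$.

\subsection{First order expansion}
Fix $l,l'$ as in Lemma \ref{LEM:sat}; implicit constants may depend on them. Let $0<\tau\ll1$. Throughout, $s$ and $s'$ are $O(\tau)$. We approximate the evolution of $r_l$ over a time $s$ by
\[
a(s)=q(l,sl)+c(s),\qquad c(s)=\int_0^se^{t\LL_0}\LL_1q\big(l,(s-t)l\big)\,dt .
\]
By Duhamel's formula, $\LL a=\dd_sa+\ee$ with $\ee=\LL_1c$. The following lemma is proved in Subsection \ref{SUB:est}.

\begin{lemma}\label{LEM:exp}
The polynomials $a(s)$, $\ee(s)$, $X_{l'}c(s)$ are continuous in $s$ with values in $L^2(\mu)$. We have $a(0)=r_l$, $\ee(0)=0$, and
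\[
\|a(s)-a(0)\|\les\tau^{1-},\qquad\|\ee(s)\|\les\tau^{\frac32-\g-},\qquad\|X_{l'}c(s)\|\les\tau^{\frac52-\g-}.
\]
Moreover, there are cylindrical polynomials $a_j(s)$ of degree at most three, smooth in $s$, such that $a_j\to a$, $\LL a_j-\dd_sa_j\to\ee$, and $X_{l'}a_j\to X_{l'}a$ in $L^2(\mu)$, uniformly in $s$.
\end{lemma}

The last statement allows us to use $a$ in test functions, in the sense of distributions in $s$. We do so without further comment.

\subsection{The proof of Lemma \ref{LEM:sat}}
Let $a',c',\ee'$ be the objects obtained by exchanging $l$ and $l'$, evaluated at $s'$. Write $X=X_l(s)$, $X'=X_{l'}(s')$, $\dot a=\dd_sa$, $\dot a'=\dd_{s'}a'$, and $\dd=\dd_s+\dd_{s'}$. Set
\[
\Xi(s,s')=2\sin\big((s'-s)\,l\cdot l'\big)\,q(l+l',sl+s'l').
\]
By \eqref{q} and \eqref{qsmall},
\begin{equation}\label{Xi}
\Xi(0,s')=X_lq(l',s'l'),\qquad\LL_0\Xi=\dd\Xi,\qquad\|\Xi\|\les\tau,\qquad\|\LL_1\Xi\|\les\tau^{2-\g-}.
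\end{equation}
For a test polynomial $G$, define the following distribution in $(s,s')$:
\[
\M^G=\I\big(XX'G+\dot a\,X'G+\dot a'XG+G\,\dd_{s'}\Xi+G\,\dot a\,\dot a'\big).
\]
This is a substitute for $\I\big((X+\dot a)(X'+\dot a')G\big)$, which would vanish if $X$ and $a$ were evolved by the exact flow. We shall prove that $\M^G=o(\tau)$ when tested against bumps at scale $\tau$. For a smooth $\chi(s,s')$ compactly supported in $\{0<s<\tau,\ |s'|\les\tau\}$, set
\[
\|\chi\|_*=\sum_{i,j\in\{0,1\}}\tau^{i+j}\|\dd_s^i\dd_{s'}^j\chi\|_{L^1}.
\]

\smallskip\noindent
{\bf Step 1: a transport equation.} Let $G_1$ be another test polynomial. For $\Y\in\{1,X,X',XX'\}$, we have $D\Y G=\dd\Y G+\Y G_1+R_\Y$, where
\begin{equation}\label{R}
R_\Y=\LL_1\Y G+\Y\big((\dt+\LL_0)G-G_1\big).
\end{equation}
Let $\mathcal R$ be the supremum of $\|R_\Y\|$ over $\Y,s,s'$. Applying $\I\circ D=0$ to the five terms in $\M^G$, we get
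\begin{align*}
-\dd\M^G-\M^{G_1}=\I\big(&R_{XX'}+\dot aR_{X'}+\dot a'R_X+R_1(\dd_{s'}\Xi+\dot a\dot a')\\
&+\dot\ee X'G+\dot\ee'XG+G(\dd_{s'}\LL_1\Xi+\dot\ee\dot a'+\dot a\dot\ee')\big).
\end{align*}
Write $\dot a=\dd_s(a-a(0))$, do the same for $\dot a'$, and move all derivatives onto $\chi$. Each derivative costs $\tau^{-1}$. By Lemma \ref{LEM:exp} and \eqref{Xi},
\begin{equation}\label{transport}
\big|\jb{\dd\M^G+\M^{G_1},\chi}\big|\les\tau^{0-}\big(\mathcal R+C_G\,\tau^{\frac12-\g}\big)\|\chi\|_* ,
\end{equation}
where $C_G$ is the supremum of $\|\Y G\|$.

\smallskip\noindent
{\bf Step 2: the boundary value at $s=0$.} For $s\ge0$, let $\tilde\chi(s,s')=\int_0^\infty\chi(s+h,s'+h)\,dh$, so that $\dd\tilde\chi=-\chi$. Let $\eta$ be smooth and nondecreasing, equal to $0$ near $(-\infty,0]$ and to $1$ on $[1,\infty)$. Then $\chi_\eps=\eta(s/\eps)\tilde\chi$ satisfies $\|\chi_\eps\|_*\les\tau\|\chi\|_*$ uniformly in $\eps$. For small $\eps$,
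\begin{equation}\label{ibp}
\jb{\M^G,\chi}=\jb{\dd\M^G,\chi_\eps}+\jb{\M^G,\eps^{-1}\eta'(s/\eps)\tilde\chi}.
\end{equation}
Put $\tilde G(s')=X'G+\dot a'G$. The terms of $\M^G$ which contain $\dot a$ add up to
\[
\I(\dot a\,\tilde G)=-\I\big(a\,D\tilde G+\ee\,\tilde G\big).
\]
After smoothing in $s'$, this is continuous in $s$, with value $-\I(r_lD\tilde G)$ at $s=0$. The other terms of $\M^G$ are also continuous in $s$ after smoothing in $s'$. Since $X_la'=\Xi(0,s')+X_lc'$, their value at $s=0$ is $\I(X_l\tilde G-G\,\dd_{s'}X_lc')$. Hence, as $\eps\to0$, the last term of \eqref{ibp} tends to
\[
\int\tilde\chi(0,s')\,\I\big(Y_l\tilde G-G\,\dd_{s'}X_lc'\big)\,ds' .
\]
The contribution of $Y_l\tilde G$ vanishes because $l$ is good. By Lemma \ref{LEM:exp}, the rest is $O(C_G\tau^{\frac32-\g-}\|\chi\|_*)$. Combining this with \eqref{transport}, we obtain
\begin{equation}\label{iter}
|\jb{\M^G,\chi}|\les\sup_\eps|\jb{\M^{G_1},\chi_\eps}|+\tau^{1-}\big(\mathcal R+C_G\,\tau^{\frac12-\g}\big)\|\chi\|_* .
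\end{equation}

\smallskip\noindent
{\bf Step 3: the choice of $G_1$.} Fix $G$. Given $\Ld\gg1$, let $G_1=(\dt+\LL_0)G+G_\Ld$, where $G_\Ld$ is $\LL_1G$ with the series $\sum_kw_kX_k$ and the series defining each $r_k$ truncated at frequency $\Ld$.

Since $X_l$ and $X_{l'}$ commute with $\LL_1$, at $s=s'=0$ we have $R_\Y=\Y(\LL_1G-G_\Ld)$. The omitted tails have the form $\sum_{|k|>\Ld}w_ku_{n-k}$, its conjugate, or $Q_p[\ind_{\{|n|>\Ld\}}]$. They are $O(\Ld^{\g-1})$ in $L^2(\mu)$, and by \eqref{XQ} so are their images under $X_l$ and $X_{l'}$. Moreover, $R_\Y$ is Lipschitz in $(s,s')$ with constant $O(\Ld^C)$, for some $C=C(G)\geq 1$. Thus
\[
\mathcal R\les\Ld^{\g-1}+\tau\Ld^C .
\]
Next, apply \eqref{iter} to the pair $(G_1,0)$ in place of $(G,G_1)$. The polynomial $G_1$ has bounded degree and $O(\Ld^2)$ monomials with frequencies $O(\Ld)$. So the corresponding constants are $O(\Ld^C)$, after increasing $C$, and
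\[
|\jb{\M^{G_1},\chi_\eps}|\les\Ld^C\tau^{1-}\|\chi_\eps\|_*\les\Ld^C\tau^{2-}\|\chi\|_* .
\]
We choose $\Ld=\tau^{-1/(2C)}$ and recall that $\g<\frac12$. Then \eqref{iter} yields, for some $\delta>0$,
\begin{equation}\label{small}
|\jb{\M^G,\chi}|\les\tau^{1+\delta}\|\chi\|_* .
\end{equation}

\smallskip\noindent
{\bf Step 4: the commutator.} Since $l'$ is good, \eqref{small} also holds after exchanging $(l,s)$ with $(l',s')$. This exchange changes the sign of $\Xi$. In the difference of the two distributions, all terms containing $\dot a$ or $\dot a'$ cancel. By \eqref{Xi}, what remains is
\[
\I\big([X,X']G+G\,\dd\Xi\big)=\I\big([X,X']G-\Xi\,DG-G\,\LL_1\Xi\big).
\]
Test this against $\chi=\tau^{-2}\chi_0(s/\tau,s'/\tau)$, where $\chi_0\in C_c^\infty((0,1)^2)$ and $\iint(s'-s)\chi_0=1$. Divide by $\tau$ and let $\tau\to0$. From \eqref{small}, \eqref{Weyl}, \eqref{qsmall}, and \eqref{Xi}, we conclude that
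\[
2(l\cdot l')\,\I\big(X_{l+l'}G-r_{l+l'}DG\big)=0 .
\]
This proves Lemma \ref{LEM:sat}. \qed

\subsection{The proof of Lemma \ref{LEM:exp}}\label{SUB:est}
The bound on $a(s)-a(0)$ follows from \eqref{qsmall}. Let $w_k(t)=\cos(t\jb k)w_k+\jb k^{-1}\sin(t\jb k)v_k$. By \eqref{q},
\begin{equation}\label{c}
c(s)=2\sum_k\int_0^s\sin\big((s-t)k\cdot l\big)\,w_k(t)\,q(k+l,sl+tk)\,dt+\int_0^s\kappa\big(l,(s-t)l\big)w_{-l}(t)\,dt .
\end{equation}
The last term is annihilated by $X_{l'}$ and contributes $O(\tau^{2-})$ to $\ee$, so we discard it. Set
\[
m_k=\min(1,\tau\jb k),\qquad\ld_k=\tau^{-1}+\jb k .
\]
The functions $\sin((s-t)k\cdot l)$ and $\sin((sl+tk)\cdot l')$ are $O(m_k)$, and their $t$-derivatives are $O(m_k\ld_k)$. If $|\phi|\le A$ and $|\phi'|\le A\ld_k$, then an integration by parts gives
\begin{equation}\label{osc}
\bigg|\int_0^se^{it\Om}\phi(t)\,dt\bigg|\les\tau A\min\Big(1,\frac{\ld_k}{|\Om|}\Big).
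\end{equation}

\smallskip\noindent
{\bf Estimate of $X_{l'}c$.} By \eqref{q}, up to a term of size $O(\tau^{3-})$ coming from $\kappa$ and $k=-l-l'$,
\[
X_{l'}c(s)=4\sum_k\int_0^s\sin\big((s-t)k\cdot l\big)\sin\big((sl+tk)\cdot l'\big)\,w_k(t)\,q(k+l+l',sl+tk)\,dt .
\]
The terms of this series are orthogonal. The symbol of $q(k+l+l',sl+tk)$ is $e^{it\Om(n,k)}$ times a phase with $t$-derivative $O(\jb k)$. Using \eqref{osc} with $A\sim m_k^2$, then \eqref{Qnorm} and Lemma \ref{LEM:count}\,(ii), we get
\[
\|X_{l'}c(s)\|^2\les\tau^{6-}+\tau^2\sum_k\jb k^{2\g-2}m_k^4\ld_k\jb k^{-4+}\les\tau^{5-2\g-}.
\]

\smallskip\noindent
{\bf Estimate of $\ee=\LL_1c$.} There are three contributions.

\smallskip\noindent
{\bf Case 1:} $\LL_1$ falls on $w_k(t)$. Here $\LL_1w_k(t)=-\jb k^{2\g-1}\sin(t\jb k)r_{-k}$. By the triangle inequality and \eqref{Qnorm}, the contribution is
\[
\les\tau\sum_km_k\jb k^{2\g-3+}\les\tau^{2-2\g-}.
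\]

\smallskip
Otherwise, $\LL_1$ produces the products $w_k(t)w_{k'}X_{k'}q(k+l,sl+tk)$. We split
\[
w_k(t)w_{k'}=\wick{w_k(t)w_{k'}}+\ind_{\{k'=-k\}}\jb k^{2\g-2}\cos(t\jb k).
\]

\smallskip\noindent
{\bf Case 2:} the Wick products. They are independent of $u$, and orthogonal for distinct unordered pairs $\{k,k'\}$. By \eqref{q}, $\|X_{k'}q(k+l,\zeta)\|\les\jb{k+k'}^{-1}(\jb k+\jb{k'})^{0+}$, including the term $\kappa$. Hence the contribution is
\[
\les\tau\Big(\sum_{k,k'}m_k^2\jb k^{2\g-2+}\jb{k'}^{2\g-2+}\jb{k+k'}^{-2}\Big)^{\frac12}\les\tau\Big(\sum_km_k^2\jb k^{4\g-4+}\Big)^{\frac12}\les\tau^{2-2\g-}.
\]

\smallskip\noindent
{\bf Case 3:} the contraction $k'=-k$. No term $\kappa$ occurs, since $l\ne0$. The contribution is $Q_l[b]$, where
\[
b_n=-4\sum_k\jb k^{2\g-2}\int_0^s\sin\big((s-t)k\cdot l\big)\sin\big(t|k|^2+sk\cdot l\big)\cos(t\jb k)\,e^{i(sl+tk)\cdot(2n+l)}dt .
\]
Expanding the second sine produces the phases $\pm t\,\Om(n,\pm k)$. We use \eqref{osc} with $A\sim m_k$ and Lemma \ref{LEM:count}\,(i) on each dyadic block $\jb k\sim R$. This gives
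\[
|b_n|\les\tau\sum_RR^{2\g-2}\min(1,\tau R)\min\big(R^2,(\tau^{-1}+R)R^{0+}\big).
\]
The blocks $R\le\tau^{-1/2}$ give $\tau^2\sum R^{2\g+1}\les\tau^{\frac32-\g}$. The remaining blocks give $\tau\sum R^{2\g-1+}\les\tau^{\frac32-\g-}$, as $\g<\frac12$.

\smallskip
Since $2-2\g>\frac32-\g$, the bound on $\ee$ follows. All the series above converge uniformly in $s$, which gives the continuity. To construct $a_j$, replace $q(l,\cdot)$ by its truncation to $|n|\le\Ld$ in the definitions of $a$ and $c$, and keep only $|k|\le\Ld'$ in $\LL_1q$. Let first $\Ld\to\infty$, using the remarks after \eqref{XQ}. Then let $\Ld'\to\infty$, using the uniform convergence of the series. \qed

\section{Removal of the interaction}\label{SEC:5}

We now use Proposition \ref{PROP:good} to pass from the Gibbs measure to the Gaussian measure, and from the full dynamics to an explicitly solvable one.

\subsection{Cancellation of the potential}
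Call a polynomial \emph{admissible} if it is generated by time-dependent cylindrical polynomials and by forms $Q_p[b(t)]$ with $b$, $\dt b$, and $\Om(\cdot,p)b$ bounded, locally uniformly in $t$. The identities $\I(DP)=\I(Y_kP)=0$ extend to functions
\begin{equation}\label{class}
P=\Gamma(t,P_1,\dots,P_m),\qquad\Gamma\in C_c^\infty,\quad P_i\text{ real and admissible}.
\end{equation}
Indeed, one first uses the density of polynomials in Gaussian Sobolev spaces, and then truncates the symbols. For $L\ge1$, set
\[
V_L=\sum_{|k|\le L}w_kr_k,\qquad U_L=\sum_{|k|\le L}v_kr_k,\qquad D_L=D-\sum_{|k|\le L}w_kX_k+U_L .
\]
In this section, $V_L$ always refers to this truncation. By Jensen's inequality in the modes $|k|\le L$ and \eqref{Seong},
\begin{equation}\label{Jensen}
\sup_L\E\big[\ind_{\{|M|\le K\}}e^{-p(V-V_L)}\big]\le\E\big[\ind_{\{|M|\le K\}}e^{-pV}\big]<\infty
\end{equation}
for all $p<\infty$.

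\begin{lemma}\label{LEM:cancel}
For $P$ as in \eqref{class} and $|l|\le L$,
\begin{equation}\label{cancel}
\I\big(e^{V_L}D_LP\big)=0,\qquad\I\big(e^{V_L}(X_lP-r_lD_LP)\big)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Psi(y,r)$ be a smooth compactly supported function of $y=(w_k,v_k)_{|k|\le L}$ and $r=(r_k)_{|k|\le L}$. Write $D_y\Psi=\dd_y\Psi\cdot\LL y$. We claim that
\begin{equation}\label{chain}
\I\Big(\Psi DP+(D_y\Psi)P-\sum_{|k|\le L}\dd_{r_k}\Psi\,X_kP\Big)=0 .
\end{equation}
Let $r_k^N$ be $r_k$ with $u$ replaced by $\pi_Nu$. Then $\|r_k^N-r_k\|\les N^{-1}$, $\|\LL r_k^N\|\les\sqrt{\log N}$, and $X_{k'}r^N_k\to0$. Put $\Psi^N=\Psi(y,r^N)$ and $P^N_k=(\dd_{r_k}\Psi)(y,r^N)P$. The Liouville equation gives
\[
\I\big(\Psi^NDP+(D_y\Psi^N)P\big)=-\sum_k\I\big(P_k^N\LL r_k^N\big)=\sum_k\I\big(r_k^NDP^N_k\big).
\]
Since $\|DP_k^N\|\les\sqrt{\log N}$, we may replace $r_k^N$ by $r_k$ in the last expression, up to $o(1)$. As $k$ is good,
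\[
\I(r_kDP^N_k)=\I(X_kP_k^N)\longrightarrow\I(\dd_{r_k}\Psi\,X_kP).
\]
This proves \eqref{chain}. Now take $\Psi=e^{V_L}$ and $\Psi=r_le^{V_L}$, multiplied by cutoffs. The cutoffs are removed by dominated convergence and \eqref{Jensen}.
\end{proof}

\subsection{The triangular system}
Assume (A). Without the potential, the Hamiltonian system becomes
\begin{equation}\label{tri}
\dt u=i\Delta u,\qquad\dt z_k=-i\jb kz_k-\tfrac i{\sqrt2}\jb k^\g r_{-k}.
\end{equation}
Its flow $\Phi_t\colon(\hat u,\hat z)\mapsto(u,z)$ is
\begin{gather*}
u=e^{it\Delta}\hat u,\qquad z_k=e^{-it\jb k}\big(\hat z_k-\Theta_k(t,\hat u)\big),\\
\Theta_k(t)=\frac{i\jb k^\g}{\sqrt2}\int_0^te^{is\jb k}q(-k,-sk)\,ds .
\end{gather*}
Thus $\Theta_k=Q_{-k}[\theta]$, where $|\theta_n|\les\jb k^\g\jb{\Om(n,-k)+\jb k}^{-1}$ for bounded $t$. In particular, $\Theta_k$ is admissible. Let $X^{>L}=\sum_{|k'|>L}w_{k'}X_{k'}$. We claim that, locally uniformly in $t$ and for each $l$,
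\begin{equation}\label{Theta}
\sum_k\big(\|\Theta_k\|^2+\|X_l(t)\Theta_k\|^2\big)<\infty,\qquad\lim_{L\to\infty}\sum_{|k|\le L}\|X^{>L}\Theta_k\|^2=0 .
\end{equation}
The first bound follows from \eqref{Qnorm}, \eqref{XQ}, and Lemma \ref{LEM:count}\,(iii). In the second, the constant in \eqref{XQ} does not occur because $k'\neq k$. Therefore
\[
\|X^{>L}\Theta_k\|^2\les\sum_n|\theta_n|^2\sum_{|k'|>L}\jb{k'}^{2\g-2}\Big(\frac1{\jb n^2\jb{n-k+k'}^2}+\frac1{\jb{n-k}^2\jb{n-k'}^2}\Big).
\]
The inner sum is $O\big((\jb n+\jb k)^{2\g+}\jb n^{-2}\jb{n-k}^{-2}\big)$ and tends to zero as $L\to\infty$. So \eqref{Theta} follows from Lemma \ref{LEM:count}\,(iii) and dominated convergence. The argument uses only $|\theta_n|$, so it is unaffected by composition with the linear flow.

By \eqref{Theta}, $\Theta(t,\hat u)\in\ell^2$ almost surely. The Cameron-Martin theorem then shows that $\hat F_t=F_t\circ\Phi_t$ is well defined $\mu$-almost everywhere.

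In case (B), $F$ depends only on $(t,u)$ by Lemma \ref{LEM:bath}. We then define $\Phi_t$ and $\hat F_t$ in the same way, with $\Theta=0$.

\begin{proposition}\label{PROP:free}
The function $\hat F_t=\hat F$ does not depend on $t$. For all $l\in\Z^2$ and $\chi\in C_c^\infty(\R)$, it is annihilated by
\[
\V_{l,\chi}=\int\chi(t)\Big(X_l(t)+\sum_k\big(X_l(t)\Theta_k(t)\big)\dd_{z_k}+\sum_k\big(X_l(t)\overline{\Theta_k(t)}\big)\dd_{\bar z_k}\Big)dt .
\]
\end{proposition}

Note that $\V_{l,\chi}$ is of the form $(B,\vartheta)$, where $B=\Op_l[b]\in\mathcal B$ with $b_n=\int\chi(t)e^{it\Om(n,l)}dt$.

\begin{proof}
Assume (A). Let $\Phi_t^L$ be $\Phi_t$ with $\Theta_k$ replaced by zero for $|k|>L$, and define $(\hat u,\hat z)$ by $(u,z)=\Phi^L_t(\hat u,\hat z)$. This map sends $\mu$ to $\J_L\,\mu$, where
\[
\J_L=\exp\sum_{|k|\le L}\big(|z_k|^2-|\hat z_k|^2\big).
\]
On functions of $t$, $u$, and $(z_k)_{|k|\le L}$, we have $D_L=D^\triangle+X^{>L}+U_L$, where $D^\triangle$ is the total time derivative along \eqref{tri}. The variables $\hat u$ and $\hat z_k$, $|k|\le L$, are constant along \eqref{tri}, while $D^\triangle\sum_{|k|\le L}|z_k|^2=-U_L$.

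Let $\Gamma$ be a cylindrical polynomial, let $L$ be large, and take $P=\chi(t)\J_L\Gamma(\hat u,\hat z)$. Then
\[
D_LP=\J_L\big(\chi'\Gamma+\chi\,\mathcal E_L\big),\qquad\mathcal E_L=X^{>L}\Gamma-\Gamma\,X^{>L}\sum_{|k|\le L}|\hat z_k|^2 .
\]
This $P$ may be used in \eqref{cancel}. To see this, multiply it by cutoffs in the finitely many variables involved, and remove them after changing variables to $(\hat u,\hat z)$. In these variables the measure is $\mu$, and \eqref{Jensen} still applies, because $M$ and $V-V_L$ do not involve the shifted modes.

In the new variables, the $\hat z_k$, $|k|\le L$, are independent standard Gaussians, independent of all $X^{>L}\Theta_{k'}$. Hence \eqref{Theta} gives $\|\mathcal E_L\|\to0$. Moreover, $V-V_L\to0$ in probability. Also, $F_t\circ\Phi^L_t\to\hat F_t$ in probability, since translations by Cameron-Martin vectors act continuously for this convergence. With \eqref{Jensen}, it follows that $(F_te^{-(V-V_L)})\circ\Phi_t^L\to\hat F_t$ boundedly in $L^2(\mu)$.

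The first identity in \eqref{cancel} therefore becomes $\int\chi'(t)\E[\hat F_t\Gamma]\,dt=0$. So $\hat F_t$ does not depend on $t$.

For the second identity, note that in the new variables $r_l=q(l,tl)$, and $X_l$ is the integrand of $\V_{l,\chi}$, with the sums restricted to $|k|\le L$. Furthermore,
\[
X_l\J_L=-\J_L\,X_l\sum_{|k|\le L}|\hat z_k|^2,\qquad-\int\chi'(t)\,q(l,tl)\,dt=\dot Q_B .
\]
Letting $L\to\infty$ and comparing with \eqref{adj}, we get $\E[\hat F\,\V_{l,\chi}^*\Gamma]=0$.

In case (B), take $P=\chi(t)\Gamma(\hat u)$, so that $D_LP=\chi'\Gamma+\chi X^{>L}\Gamma+\chi U_L\Gamma$. The term with $U_L$ contributes nothing to \eqref{cancel}, because it is linear in $v$ and $F$ does not depend on $v$. The rest of the argument is unchanged.
\end{proof}

\section{Proof of the rigidity theorem}\label{SEC:6}

Let $\mathfrak g$ be the Lie algebra of the fields $(B,\vartheta)$ which annihilate $\hat F$ (Lemma \ref{LEM:Lie}). Let $E_{m,n}$ be the matrix unit sending $e_n$ to $e_m$.

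\subsection{Rotations of the Schr\"odinger modes}

\begin{lemma}\label{LEM:rot}
For every finite traceless matrix $B$, there is $\vartheta$ such that $(B,\vartheta)\in\mathfrak g$.
\end{lemma}

\begin{proof}
Given $j\in\Z$, choose $\chi\in C_c^\infty(\R)$ with $\int\chi(t)e^{itj'}dt=\ind_{\{j'=j\}}$ for all $j'\in\Z$. By Proposition \ref{PROP:free}, the operator
\[
S_{l,j}=\Op_l\big[\ind_{\{\Om(n,l)=j\}}\big]
\]
is the first component of an element of $\mathfrak g$.

Fix $n$ and take $l=(2,3)$, $l'=(-1,-3)$, $j'=\Om(n,l')$, and $j=\Om(n+l',l)$. Since $l$ and $l'$ are linearly independent, $S_{l,j}S_{l',j'}=E_{n+(1,0),n}$. On the other hand, $S_{l',j'}S_{l,j}e_{n+d}\ne0$ requires
\[
d\cdot l=l\cdot l'=-11,\qquad d\cdot l'=11 .
\]
This forces $d=(0,-\frac{11}3)\notin\Z^2$. Hence $[S_{l,j},S_{l',j'}]=E_{n+(1,0),n}$. By the symmetries of the lattice, we obtain $E_{m,n}$ whenever $|m-n|=1$. These matrices generate all finite traceless matrices.
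\end{proof}

\subsection{Shifts of the wave modes}

\begin{lemma}\label{LEM:wave}
The function $\hat F$ depends only on $u$.
\end{lemma}

\begin{proof}
This is already known in case (B), so assume (A). By Lemma \ref{LEM:bath}, $\hat F$ does not depend on $z_0$. Fix $k\ne0$ and set $l=-k$.

We have $X_l(t+\pi)=(-1)^{|l|^2}X_l(t)$. So the weight $(-1)^{|l|^2}\chi(t-\pi)-\chi(t)$ in Proposition \ref{PROP:free} gives an element of $\mathfrak g$ with $B=0$. Let $\chi$ tend to the Dirac mass at $0$. Since $\Theta(0)=0$, we obtain $(0,\vartheta)\in\mathfrak g$, where
\[
\vartheta_{k'}=X_l\Theta_{k'}(\pi),\qquad\vartheta'_{k'}=X_l\overline{\Theta_{k'}(\pi)} .
\]

By Lemmas \ref{LEM:Lie} and \ref{LEM:rot}, the set of $\vartheta$ with $(0,\vartheta)\in\mathfrak g$ is invariant under $X_B$ for $B=E_{n,n}-E_{m,m}$, $m\ne n$. The monomials $\bar u_{m'}u_{n'}$ and the constants are eigenvectors of this $X_B$, with eigenvalues in $\{0,\pm i,\pm2i\}$. Only $\bar u_mu_n$ has eigenvalue $-2i$. A polynomial in $X_B$ therefore extracts this monomial.

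Take $m=n-2k$. The monomial $\bar u_{n-2k}u_n$ occurs only in $\vartheta_k$ and $\vartheta'_{-k}$. Thus
\begin{equation}\label{shift}
\bar u_{n-2k}u_n\big(\alpha_n\dd_{z_k}+\beta_n\dd_{\bar z_{-k}}\big)\in\mathfrak g
\end{equation}
for coefficients $\alpha_n,\beta_n$ which we now compute.

Let $j_n=\Om(n,-k)=|k|^2-2n\cdot k$. The numbers $j_n\pm\jb k$ are never even integers: if $\jb k$ is an integer, then it has the parity of $\jb k^2=1+|k|^2$. Consequently, $e^{i\pi(j_n\pm\jb k)}-1$ is nonzero and independent of $n$. It follows that
\[
\Theta_k(\pi)=Q_{-k}\Big[\frac{C_k}{j_n+\jb k}\Big],\qquad\overline{\Theta_{-k}(\pi)}=Q_{-k}\Big[\frac{C_k'}{j_n-\jb k}\Big]
\]
with $C_k,C_k'\ne0$. By \eqref{XQ} and $j_{n-k}=j_n+2|k|^2$, the coefficients $\alpha_n$ and $\beta_n$ are nonzero, and $\alpha_n/\beta_n$ is a constant multiple of
\[
\frac{(j_n-\jb k)(j_n-\jb k+2|k|^2)}{(j_n+\jb k)(j_n+\jb k+2|k|^2)} .
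\]
This is a nonconstant rational function of $j_n$, and $j_n$ takes infinitely many values. So there are two values of $n$ for which the vectors $(\alpha_n,\beta_n)$ are linearly independent.

Test \eqref{shift} against products of a polynomial in $u$ and a polynomial in $z$. The polynomials in $u$ are dense and $\bar u_{n-2k}u_n\ne0$ almost surely, so the monomial can be dropped. Hence $\dd_{z_k}$ and $\dd_{\bar z_{-k}}$ annihilate $\hat F$ for every $k\ne0$. This proves the lemma.
\end{proof}

\subsection{The proof of Theorem \ref{THM:2}}
By Lemmas \ref{LEM:rot} and \ref{LEM:wave}, $X_B$ annihilates $\hat F=\hat F(u)$ for every finite traceless matrix $B$. By the density of polynomials, $X_B\hat F=0$ in the sense of distributions in the finitely many variables involved. Thus, for each $N\geq 1$, the function $\hat F$ is invariant under the special unitary group acting on $\pi_Nu$. This group is transitive on spheres, so $\hat F$ is a function of $M_N$ and $u-\pi_Nu$.

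Let $g$ be a bounded function of $\pi_{N_0}u$. For $N\ge N_0$, the independence of $\pi_Nu$ and $u-\pi_Nu$ gives
\begin{equation}\label{tail}
\E[\hat Fg]=\E\big[\hat F\,\E[g\,|\,M_N]\big].
\end{equation}
For large $N$, let $p_N$ be the density of $M_N-M_{N_0}$, which is a sum of independent centered exponential variables. The characteristic functions converge and are dominated by a fixed integrable function. Hence $p_N$ converges uniformly to the continuous density $p$ of $M-M_{N_0}$. We have
\[
\E[g\,|\,M_N=x]=\frac{\E[g\,p_N(x-M_{N_0})]}{\E[p_N(x-M_{N_0})]},
\]
and the same formula holds for $M$ with $p$ in place of $p_N$. The limiting denominator is the density of $M$, which is almost surely positive at $x=M$. Since $M_N\to M$, it follows that $\E[g\,|\,M_N]\to\E[g\,|\,M]$ in probability.

Letting $N\to\infty$ in \eqref{tail}, we get $\E[\hat Fg]=\E\big[\E[\hat F\,|\,M]\,g\big]$ for all such $g$. Therefore $\hat F$ is a function of $M$. Since $\Phi_t$ preserves $M$, the function $F_t=\hat F\circ\Phi_t^{-1}$ is the same function of $M$. This completes the proof of Theorem \ref{THM:2}, and hence of Theorem \ref{THM:1}. \qed

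\end{document}
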